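\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fO}{\mathfrak{O}}
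\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\title[Lattices in covers of Hermitian groups]{Non-residually finite
lattices in covers of Hermitian Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
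We prove that an irreducible lattice in a Hermitian Lie group of real
rank at least two with infinite centre is never residually finite, and in
the universal cover we compute the intersection of its finite index
subgroups. This was known, by an argument of Deligne, for lattices with
the congruence subgroup property. Our proof does not use that property.
It rests on rational curves in the reductions of Shimura varieties.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $H$ be a connected semisimple Lie group, and let $\Lambda$ be a
lattice in $H$. If $H$ is linear then $\Lambda$ is residually finite.
Deligne discovered that this can fail for non-linear groups
(\cite{Del78}): for $n \geq 2$, every finite index subgroup of the inverse
image of $\Sp_{2n}(\Z)$ in the universal cover of $\Sp_{2n}(\R)$ contains
$2\pi_1(\Sp_{2n}(\R))$. Raghunathan obtained cocompact examples in covers
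of $\Spin(2,n)$ (\cite{Rag84}). Both proofs start from the congruence
subgroup property. Thanks to the computation of the metaplectic kernel by
Prasad and Rapinchuk (\cite{PR96}), the same argument applies whenever the
congruence kernel is known to be central. In rank one the known results
go in the opposite direction: residual finiteness is preserved for
Fuchsian groups, and for arithmetic lattices of the simplest type in
$\SU(n,1)$ by work of Hill and of Stover and Toledo (\cite{Hil,ST}). The
general problem is surveyed in \cite{Sto}.

In higher rank the centrality of the congruence kernel is a conjecture of
Serre. To our knowledge it is still open for many anisotropic groups of
types $A_n$, $D_4$ and $E_6$ (see \cite{PR10}). These include the norm one
groups of quaternion division algebras, which give the irreducible
cocompact lattices in $\SL_2(\R)^r$, and the unitary groups of division
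algebras, which give cocompact lattices in $\SU(r,s)$. The method above
therefore leaves open whether Deligne's theorem holds for these lattices.
We show in this article that it does.

More precisely, let $G$ be a simply connected, absolutely almost simple
group over a totally real field $F$. Suppose that
$G_\infty = G(F\otimes_\Q\R)$ has real rank at least $2$ and that its
symmetric space is Hermitian. The group $\pi_1(G_\infty)$ is then free
abelian, with one generator for each non-compact factor. Let $\wt\Gamma$
be the inverse image of an arithmetic subgroup of $G(F)$ in the universal
cover of $G_\infty$. We prove that \emph{the intersection of the finite
index subgroups of $\wt\Gamma$ is the group of elements of
$\pi_1(G_\infty)$ whose coordinates have even sum} (Theorem \ref{main}).
In fact it is enough that one factor be Hermitian, as long as the others
have a compact maximal torus.

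The idea is to reduce modulo primes. If a finite index subgroup lifts to a
cyclic cover of $G_\infty$ of degree $N$, then some automorphic line
bundle becomes an $N$-th power on a finite \'etale cover of a Shimura
variety. We know nothing about this cover, except that it extends to a
finite \'etale cover modulo almost every prime. But the projective line is
simply connected in every characteristic. So for almost all $p$, the
degree of the line bundle on any rational curve in characteristic $p$ is
divisible by $N$ (Proposition \ref{divisible}).

For unitary groups of rank at least $2$ we construct such curves through
the reductions of a single special point, with degrees $1-p$ or $(1,-p)$
(Theorem \ref{pencil}). Letting $p$ vary then leaves only one double
cover. The construction is modelled on Moret-Bailly's pencil of
supersingular abelian surfaces (\cite{MB}). Curves of the same kind occur
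in the Goren--Oort strata of quaternionic Shimura varieties (\cite{TX})
and in affine Deligne--Lusztig varieties (\cite{CKV}). Groups of other
types are handled by finding suitable unitary subgroups.

We deduce a necessary and sufficient condition for a lattice in any cover
of $G_\infty$ to be residually finite (Theorem \ref{lattices}). It also
follows that these arithmetic groups are never good in the sense of Serre
(Corollary \ref{notgood}), and that multiplier systems have half-integral
weight on all of them, congruence or not (Corollary \ref{weights}).

We do not prove any case of the congruence subgroup property. The method
also says nothing about groups such as $\SL_2(\R)\times\SL_2(\CC)$, where
no Shimura variety is available, or about the remaining lattices in
$\SU(n,1)$.

\subsection{Plan of the article}

Section \ref{covers} contains the statement of the main theorem and the
easy one of its two inclusions.

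In Section \ref{curves} we construct rational curves on unitary Shimura
varieties in positive characteristic, and compute their degrees.

These curves are used in Section \ref{typeA} to prove the theorem for
groups of type $A$, and the other types are reduced to this one in
Section \ref{others}.

The applications are collected in Section \ref{appl}.

\subsection{Notation}

We denote by $\Qb$ the algebraic closure of $\Q$ in $\CC$. Throughout, $F$
is a totally real number field and $G$ is a simply connected, absolutely
almost simple algebraic group over $F$. For a real place $v$ we write
$G_v = G(F_v)$, which is a connected Lie group, and we set
$G_\infty = \prod_v G_v$. Let $\wt G_\infty$ be the universal cover of
$G_\infty$ and $\Pi = \pi_1(G_\infty)$. If $\Gamma$ is a subgroup of
$G(F)$, then $\wt\Gamma$ is its inverse image in $\wt G_\infty$, a central
extension of $\Gamma$ by $\Pi$.

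For a group $\Lambda$, let $\res(\Lambda)$ be the intersection of its
finite index subgroups. It does not change when $\Lambda$ is replaced by a
finite index subgroup, and any homomorphism $\Lambda' \to \Lambda$ sends
$\res(\Lambda')$ into $\res(\Lambda)$.

In a simply laced root system all roots are called long. If $\mathcal{C}$
is a condition, $[\mathcal{C}]$ is $1$ when it holds and $0$ otherwise.

\section{Covering groups}
\label{covers}

\subsection{Fundamental groups}

Suppose that $G_v$ has a compact maximal torus. Each root of this torus
defines a homomorphism to $G_v$ from either $\SU(2)$ or $\SL_2(\R)$, and
is called compact or non-compact accordingly. The compact roots are those
of a maximal compact subgroup. Hence $\pi_1(G_v)$ is the quotient of the
coroot lattice by the span of the compact coroots. We say that $G_v$ is
Hermitian if it is not compact and its symmetric space is Hermitian.

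\begin{lemm}
\label{pi1}
If there is no long non-compact root then $G_v$ is simply connected.
Otherwise $\pi_1(G_v)$ has a generator $e_v$ such that $\alpha^\vee$ has
class $\pm e_v$ for every long non-compact root $\alpha$. The order of
$e_v$ is infinite if $G_v$ is Hermitian, and is $2$ if not.
\end{lemm}

\begin{proof}
We may assume that $G_v$ is not compact. By the theorem of Borel and de
Siebenthal (\cite[Theorem 6.96]{Kna}) there is a base with exactly one
non-compact simple root $\beta$, and the coefficient of $\beta$ in the
highest root is $1$ or $2$. It is $1$ exactly in the Hermitian case, and
then $\beta$ is long. Let $c(\alpha)$ be the coefficient of $\beta$ in a
root $\alpha$. Then $\alpha$ is non-compact if and only if
$c(\alpha) = \pm1$, and the coefficient of $\beta^\vee$ in $\alpha^\vee$
is the integer $c(\alpha)|\beta|^2/|\alpha|^2$. If $\beta$ is long we get
the result with $e_v$ the class of $\beta^\vee$. If $\beta$ is short, no
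long root is non-compact, and the coroot of the highest root is a compact
coroot with coefficient $1$, so that $\pi_1(G_v) = 0$.
\end{proof}

\subsection{Statement of the result}

\begin{defi}
We say that $G$ is admissible if every $G_v$ has a compact maximal torus,
at least one $G_v$ is Hermitian, and $G_\infty$ has real rank at least
$2$.
\end{defi}

In this case let $\Sigma$ be the set of real places with
$\pi_1(G_v) \neq 0$. Then $\Pi$ is the direct sum of the cyclic groups
generated by the $e_v$, $v \in \Sigma$. We consider its subgroup of index
$2$
$$
\Pi^{\ev} = \Big\{ \sum_{v\in\Sigma} n_v e_v \ :\
\sum_{v \in \Sigma} n_v \text{ is even} \Big\}.
$$
It does not depend on the signs of the $e_v$.

\begin{theo}
\label{main}
Let $G$ be admissible, and let $\Gamma$ be an arithmetic subgroup of
$G(F)$. Then $\res(\wt\Gamma) = \Pi^{\ev}$.
\end{theo}

All arithmetic subgroups are commensurable, so $\res(\wt\Gamma)$ depends
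only on $G$.

\subsection{The metaplectic cover}

One of the two inclusions is well known.

\begin{prop}
\label{upper}
We have $\res(\wt\Gamma) \subset \Pi^{\ev}$.
\end{prop}

\begin{proof}
By \cite{Del96} and \cite[\S 10]{BD}, there is a topological central
extension of $G(\mathbf{A}_F)$ by $\{\pm1\}$ which splits over $G(F)$,
and whose pull-back to the group $\SL_2(\R)$ attached to a long root at a
real place is the non-trivial double cover. By Lemma \ref{pi1} its
restriction to $G_\infty$ is $\wt G_\infty/\Pi^{\ev}$. Like any such
extension, it splits over some compact open subgroup of the finite adelic
points. The quotient of the two splittings lifts a congruence subgroup
$\Gamma'$ to $\wt G_\infty/\Pi^{\ev}$. So
$\wt\Gamma'/\Pi^{\ev} \simeq \Gamma'\times\{\pm1\}$, and this group is
residually finite.
\end{proof}

\subsection{Functoriality}

\begin{lemm}
\label{funct}
Let $G$ be admissible, let $F'$ be a totally real finite extension of
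$F$, and let $G'$ be an admissible group over $F'$, with set of places
$\Sigma'$. Let $u : \Res_{F'/F}G' \to G$ be a homomorphism. Assume that
restriction of places maps $\Sigma'$ onto $\Sigma$, and that
$u_*e_{v'} = \pm e_v$ whenever $v' \in \Sigma'$ lies above $v$. If
Theorem \ref{main} holds for $G'$ then it holds for $G$.
\end{lemm}

\begin{proof}
The assumptions give $u_*(\Pi'^{\ev}) = \Pi^{\ev}$. Choose an arithmetic
subgroup $\Gamma'$ of $G'(F')$ with $u(\Gamma') \subset \Gamma$. Then $u$
induces a homomorphism $\wt\Gamma' \to \wt\Gamma$, so that
$\Pi^{\ev} \subset \res(\wt\Gamma)$. We conclude by Proposition
\ref{upper}.
\end{proof}

\section{Rational curves on unitary Shimura varieties}
\label{curves}

In this section and the next, $G$ is admissible of type $A_{n-1}$. So
each $G_v$ is a group $\SU(r_v,s_v)$ with $r_v + s_v = n$, the set
$\Sigma$ consists of the places where $r_vs_v \neq 0$, and
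\begin{equation}
\label{rank}
\sum_{v} \min(r_v,s_v) \geq 2.
\end{equation}
We can write $G = \SU(D,*)$, where $D$ is a central simple algebra of
degree $n$ over a totally imaginary quadratic extension $E$ of $F$, and
$*$ is an involution of $D$ inducing complex conjugation on $E$. For
$n \geq 3$ this follows from the classification (\cite[\S 26]{KMRT}), as
$G$ is an outer form at each real place. For $n=2$, the group $G$ is the
norm one group of a quaternion algebra $D_0$. We then choose any $E$, and
take $D = D_0\otimes_FE$ with the tensor product of the canonical
involution and complex conjugation.

\subsection{A special point}

\subsubsection{Choice of a CM field}

Let $M$ be a CM field of degree $n$ over $E$. By a \emph{pair} we mean a
subset of $\Hom(M,\Qb)$ of the form $P = \{a,\ov b\}$, where $a$ and $b$
are distinct embeddings with the same restriction to $E$. We denote by
$v(P)$ the real place of $F$ that they induce. If $P$ is a pair then so
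is $\ov P$. As $M$ is a CM field, the action of $\Gal(\Qb/\Q)$ on
embeddings commutes with conjugation, and so this group permutes the
pairs. (The pairs will play the role of the roots of a torus.)

\begin{lemm}
\label{CM}
There is a CM field $M$ with $E \subset M \subset D$ and $[M:E] = n$, on
which $*$ acts as complex conjugation, and such that:
\begin{enumerate}
\item $\Gal(\Qb/\Q)$ acts transitively on the set of pairs;
\item a root of unity fixed by the stabilizer of a pair is $\pm1$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $h \in D$ with $h^* = h$, let $f \in F[t]$ be the reduced
characteristic polynomial of $h$. We impose finitely many non-empty open
local conditions on $h$. They can be met simultaneously, by weak
approximation in the $F$-vector space of symmetric elements.

At each real place we ask that $f$ have $n$ distinct real roots. This is
possible because a Hermitian form can be diagonalized. At a finite place
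which splits in $E$ and at which $D$ is split, the symmetric elements
form a full matrix algebra, so $f$ can be any monic polynomial of degree
$n$. For each partition of $n$ we choose such a place, and ask that $f$
be integral with separable reduction, the degrees of the factors being
given by the partition. Finally, only finitely many quadratic extensions
of $F$ are generated by a root of unity. We choose one more such place
$w$, unramified in all of them, and ask that $\disc f$ have odd valuation
at $w$.

The splitting field $F_f$ of $f$ is then totally real. Its Galois group
over $F$ meets every conjugacy class of $S_n$, so it is $S_n$. Thus
$M = E(h)$ is a CM field of degree $n$ over $E$, on which $*$ is complex
conjugation, and $\Gal(F_fE/F) = S_n\times\Gal(E/F)$. This gives (1).

For (2), let $P = \{a,\ov b\}$, and view $F$ inside $\Qb$ through $a$. The
element of $S_n \times \Gal(E/F)$ which is the transposition of $a(h)$
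and $b(h)$, and is non-trivial on $E$, stabilizes $P$. If $\zeta$ is a
root of unity fixed by the stabilizer of $P$, then $F(\zeta)$ is an
abelian subextension of $F_fE/F$ fixed by this element. So it is
contained in $F(\sqrt{d\disc f})$, where $E = F(\sqrt d)$. That field is
ramified at $w$, hence is not generated by a root of unity. So
$\zeta \in F$, and $\zeta = \pm1$.
\end{proof}

\subsubsection{The abelian variety}
\label{abvar}

Fix such an $M$, and for each real place $v$ an embedding $\tau_v$ of $E$
above $v$. We can identify $D\otimes_{E,\tau_v}\CC$ with $M_n(\CC)$ in
such a way that $M$ is diagonal and $x^* = H_v\,\ov x^{\,t}H_v$, with
$H_v$ a diagonal matrix with entries $\pm1$. Indeed the eigenlines of $h$
are orthogonal for the Hermitian form defining $*$. We may suppose that
$H_v$ has $r_v$ entries equal to $1$.

Let $J \in M\otimes_\Q\R$ be the element with components $iH_v$, and let
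$\Phi$ be the CM type formed by the embeddings $\sigma$ of $M$ with
$\sigma(J) = i$. Exactly $r_v$ of the embeddings above $\tau_v$ belong to
$\Phi$. Choose $\xi \in M$ with $\xi^* = -\xi$ whose components are of
the form $-iH_vC_v$, with $C_v$ diagonal and positive. Using the reduced
trace, set
$$
\psi(x,y) = \Tr_{D/\Q}(x\,\xi\,y^*) \qquad (x,y \in D).
$$
This is an alternating form, for which the adjoint of left multiplication
by $d$ is left multiplication by $d^*$. Moreover
$\psi(Jx,x) = 2\sum_v \tr(x_vC_v\ov x_v^{\,t})$ is positive for
$x \neq 0$.

The algebra $B = D^{\mathrm{op}}$ acts on $D$ by right multiplication.
Adjunction for $\psi$ induces an involution $b \mapsto b'$ of $B$. Choose
an order $\fO$ of $B$ stable under this involution, and a lattice
$D_\Z \subset D$ stable under $\fO$ and under left multiplication by
$\cO_M$. We rescale $\xi$ so that $\psi$ is integral on $D_\Z$. Then
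$A_0 = (D\otimes_\Q\R)/D_\Z$, with complex structure given by left
multiplication by $J$, is an abelian variety. It has a polarization
$\lambda_0$ given by $\psi$, and commuting actions of $\fO$ and $\cO_M$.
The ring $\cO_M$ acts on $\Lie A_0$ through the elements of $\Phi$, each
with multiplicity $n$. We write $g = \dim A_0$.

\subsection{The moduli space}

\subsubsection{Complex points}
\label{complex}

Fix $m \geq 3$ and a full level $m$ structure on $A_0$. Consider abelian
schemes $A$ of relative dimension $g$ with a polarization $\lambda$ of
degree $\deg\lambda_0$, a full level $m$ structure, and an action
$\iota : \fO \to \End(A)$ such that
$\iota(b)^\vee\lambda = \lambda\iota(b')$. They are classified by a
scheme $\cM$ of finite type over $\Z[1/m]$, which is finite over the
Siegel moduli scheme (see \cite[\S 5]{Kot92}). As $A_0$ has complex
multiplication, it defines a point $x_0 \in \cM(\Qb)$. Let $X$ be the
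connected component of $\cM_{\Qb}$ containing $x_0$.

The $B$-linear complex structures on $D\otimes\R$ which are polarized by
$\psi$ are the conjugates of $J$ under the real unitary group
(\cite[Lemma 4.3]{Kot92}). So we have the usual uniformization
$$
X(\CC) = \Gamma_0\backslash G_\infty/K_\infty,
\qquad K_\infty = \prod_v S\big(U(r_v)\times U(s_v)\big).
$$
Here $\Gamma_0$ is the torsion-free group of $\gamma \in D$ such that
$\gamma^*\gamma = 1$, $\gamma D_\Z = D_\Z$, and $\gamma$ acts trivially
on $D_\Z/mD_\Z$. The reduced norm of such a $\gamma$ is a root of unity
congruent to $1$ modulo $m$, hence is $1$. So $\Gamma_0$ is an arithmetic
subgroup of $G(F)$.

\subsubsection{Line bundles}
\label{bundles}

The algebra $B\otimes_\Q\Qb$ is a product of copies of $M_n(\Qb)$,
indexed by the embeddings of $E$. For $v \in \Sigma$, choose an
idempotent $\varepsilon_v$ of rank one in the factor indexed by $\tau_v$.
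We define a line bundle on $X$ by
$$
\cL_v = \det(\varepsilon_v\Lie A^{\mathrm{univ}}).
$$
The space $\varepsilon_v(D\otimes_\Q\CC)$ is the standard representation
$\CC^n$ of $G_v$, and at a complex structure $J'$ the fibre of
$\varepsilon_v\Lie A^{\mathrm{univ}}$ is the $i$-eigenspace of $J'$ in
this space. So $\cL_v$ comes from the homogeneous line bundle attached to
the character $\chi_v$ of $K_\infty$ given by the determinant of
$U(r_v)$. This character induces an isomorphism $\pi_1(G_v) \to \Z$. We
choose the sign of $e_v$ so that its image is $1$.

\subsubsection{Spreading out}
\label{spread}

We consider rings $R = \cO_L[1/m']$, where $L \subset \Qb$ is a finite
Galois extension of $\Q$ containing the conjugates of $M$, and $m'$ is
divisible by $2m\deg\lambda_0$ and by the discriminant of $L$. For $L$
large enough and $m'$ divisible enough:
\begin{enumerate}
\item $X$ comes from an open and closed subscheme $\cX$ of $\cM_R$;
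\item $x_0$ comes from a point of $\cX(R)$, and the action of $\cO_M$
extends to the corresponding abelian scheme;
\item $\fO\otimes R$ is a product of copies of $M_n(R)$ and contains the
$\varepsilon_v$, so that the line bundles $\cL_v$ are defined on $\cX$.
\end{enumerate}
We then call $R$ a \emph{ring of definition}.

\subsection{Pencils of abelian varieties}

\subsubsection{Statement}

Let $R$ be a ring of definition and $\fp$ a maximal ideal of $R$. Let $p$
be the characteristic of $R/\fp$, let $k$ be an algebraic closure of this
field, and let $\phi \in \Gal(L/\Q)$ be the Frobenius element at $\fp$.
Reduction identifies the embeddings of $M$ with the homomorphisms
$\cO_M \to k$, and $\phi$ acts on these by composition with the $p$-th
power map. The same holds for $E$.

\begin{theo}
\label{pencil}
Let $P$ and $Q$ be disjoint pairs contained in $\Phi$, and suppose that
$\phi P = \ov Q$. Then there is a morphism $c : \PP^1_k \to \cX_k$ such
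that for all $v \in \Sigma$,
$$
\deg c^*\cL_v = [v = v(P)] - p\,[v = v(Q)].
$$
\end{theo}

The proof uses two lemmas. The first produces a large subgroup killed by
Frobenius and Verschiebung, and the second computes the Lie algebra of a
quotient.

\subsubsection{Dieudonn\'e modules}

Let $(A,\lambda)$ be the reduction of $(A_0,\lambda_0)$ over $k$. Let
$\DD$ be its covariant Dieudonn\'e module, with operators $\sF$ and
$\sV$, normalized so that $\DD/\sV\DD = \Lie A$. The action of $\cO_M$
gives a decomposition $\DD = \bigoplus_\sigma\DD_\sigma$ into free
$W(k)$-modules of rank $n$, stable under $\fO$. The operator $\sF$ maps
$\DD_\sigma$ to $\DD_{\phi\sigma}$ and $\sV$ maps $\DD_{\phi\sigma}$ to
$\DD_\sigma$. The quotient $\DD_\sigma/\sV\DD_{\phi\sigma}$ has dimension
$n$ if $\sigma \in \Phi$, and is zero otherwise. As
$\sF\sV = \sV\sF = p$, we get
\begin{equation}
\label{FV}
\sV\DD_{\phi\sigma} = p^{[\sigma\in\Phi]}\DD_\sigma,
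\qquad
\sF\DD_\sigma = p^{[\sigma\in\ov\Phi]}\DD_{\phi\sigma}.
\end{equation}
The polarization has degree prime to $p$. It gives a perfect alternating
form $\langle\,,\rangle$ on $\DD$, which pairs $\DD_\sigma$ with
$\DD_{\ov\sigma}$. Define lattices $\DD^- \subset \DD \subset \DD^+$,
dual to each other, by
$$
\DD^- = \bigoplus_\sigma p^{[\sigma\in Q]}\DD_\sigma,
\qquad
\DD^+ = \bigoplus_\sigma p^{-[\sigma\in\ov Q]}\DD_\sigma .
$$

\begin{lemm}
\label{killed}
We have $\sV\DD^+ \subset \DD^-$ and $\sF\DD^+ \subset \DD^-$.
\end{lemm}

\begin{proof}
Note that $\phi\sigma \in \ov Q$ means $\sigma \in P$, and
$\phi\sigma \in Q$ means $\sigma \in \ov P$. So by \eqref{FV} the two
inclusions amount to the inequalities
$$
[\sigma\in\Phi] \geq [\sigma\in P] + [\sigma\in Q],
\qquad
[\sigma\in\ov\Phi] \geq [\sigma\in\ov Q] + [\sigma\in\ov P].
$$
These hold because $P$ and $Q$ are disjoint subsets of $\Phi$.
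\end{proof}

\subsubsection{Quotients by subgroups of height one}

\begin{lemm}
\label{lie}
Let $S$ be a smooth curve over $k$, with absolute Frobenius $\Fr$. Let
$q : \cA' \to \cA$ be an isogeny of abelian schemes over $S$ whose kernel
is killed by the relative Frobenius, and let $\cU \subset \Lie\cA'$ be
the Lie algebra of this kernel. Then there is an exact sequence of vector
bundles
$$
0 \to \cU \to \Lie\cA' \to \Lie\cA \to \Fr^*\cU \to 0,
$$
compatible with the endomorphisms of $\cA'$ that preserve $\ker q$.
\end{lemm}

\begin{proof}
The relative Frobenius of $\cA'$ factors as $q'q$ with
$q' : \cA \to \cA'^{(p)}$, and then $q^{(p)}q'$ is the relative Frobenius
of $\cA$. Frobenius induces zero on Lie algebras. So $dq' \circ dq = 0$,
and $dq'$ takes its values in $\ker dq^{(p)} = \Fr^*\cU$. This defines
the complex. Let $d$ be the relative dimension of $\cA$ and $r$ the rank
of $\cU$. In each fibre, the kernels of $q$ and $q'$ are killed by
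Frobenius and have orders $p^r$ and $p^{d-r}$. So $dq$ has rank $d-r$ and
$dq'$ has rank $r$. The complex is thus exact in every fibre, hence
exact.
\end{proof}

\subsubsection{Construction of the curve}

\begin{proof}[Proof of Theorem \ref{pencil}]
By Lemma \ref{killed}, $\DD^-$ is a Dieudonn\'e submodule of $\DD$. It
corresponds to an isogeny $A^- \to A$ of $p$-power degree, compatible
with $\fO$ and $\cO_M$. Let $\lambda^-$ be the pull-back of $\lambda$,
and $\cK$ its kernel. The Dieudonn\'e module of $\cK$ is $\DD^+/\DD^-$,
which is killed by $\sF$ and $\sV$. So $\cK$ is a product of copies of
$\alpha_p$. We identify it with the Frobenius kernel of the vector group
$$
\fk = \Lie\cK = \sV\DD^+/\sV\DD^- \subset \Lie A^-.
$$
The subgroups of $\cK$ correspond to the subspaces of $\fk$. If the
quotient of $A^-$ by such a subgroup has Dieudonn\'e module $\DD'$, then
the subspace is $\sV\DD'/\sV\DD^-$.

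Up to an automorphism of $W(k)$ we have
$\langle\sV x,\sV y\rangle = p\langle x,y\rangle$. Therefore the
reduction of $\langle\,,\rangle$ modulo $p$ is a perfect alternating form
on $\fk$, and $\DD'$ is self-dual if and only if $\sV\DD'/\sV\DD^-$ is
Lagrangian.

Write $P = \{a,\ov b\}$, and let $\tau$ be the restriction of $a$ and $b$
to $E$. As $\phi^{-1}(Q\cup\ov Q) = \ov P \cup P$, the decomposition of
$\fk$ under $\cO_M$ is
$$
\fk = \fk_\tau\oplus\fk_{\ov\tau}, \qquad
\fk_\tau = \fk_a\oplus\fk_b, \qquad
\fk_{\ov\tau} = \fk_{\ov a}\oplus\fk_{\ov b},
$$
with four summands of dimension $n$. The subspaces $\fk_\tau$ and
$\fk_{\ov\tau}$ are isotropic and dual to each other. The ring
$\fO\otimes k$ acts on $\fk_\tau$ through its factor $M_n(k)$ indexed by
$\tau$. So $\fk_\tau \simeq k^n\otimes k^2$, the action being on the
first factor. On $\PP^1_k$, consider
$$
\cU_\tau = k^n\otimes\cO(-1) \subset \fk_\tau\otimes\cO,
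$$
and let $\cU_{\ov\tau}$ be its annihilator in $\fk_{\ov\tau}\otimes\cO$.
Then $\cU = \cU_\tau\oplus\cU_{\ov\tau}$ is a Lagrangian subbundle, stable
under $\fO$, and each of its two summands is isomorphic to $\cO(-1)^n$.
At one point $t_0$ its fibre is
$\fk_b\oplus\fk_{\ov a} = \sV\DD/\sV\DD^-$.

Let $\cH \subset \cK\times\PP^1$ be the Frobenius kernel of $\cU$, and let
$$
q : A^-\times\PP^1 \longrightarrow \cA = (A^-\times\PP^1)/\cH
$$
be the quotient map. The abelian scheme $\cA$ inherits an action of $\fO$
and a level $m$ structure, and its fibre at $t_0$ is $A$.

We check that the polarization descends. We can write $\lambda^- = \nu q$,
and so by symmetry $\lambda^- = q^\vee\nu^\vee$. Over each closed point
the Dieudonn\'e module of $\cA$ is self-dual, so $\nu^\vee$ vanishes on
the fibre of $\cH$. The vanishing of $\nu^\vee$ on the finite flat group
scheme $\cH$ is a closed condition on the base, and $\PP^1$ is reduced.
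Hence $\nu^\vee = \lambda_\cA q$ for some
$\lambda_\cA : \cA \to \cA^\vee$. From
$q^\vee\lambda_\cA q = \lambda^-$ we see that $\lambda_\cA$ is a
polarization compatible with $\fO$. It is equal to $\lambda$ at $t_0$, so
it has the same degree as $\lambda$.

We have thus defined a morphism $c : \PP^1_k \to \cM_k$. Its image is
connected and contains the reduction of $x_0$, so it lies in $\cX_k$.

It remains to compute degrees. The bundle $\Lie(A^-\times\PP^1)$ is
trivial, so Lemma \ref{lie} gives
$$
\deg c^*\cL_v = -\deg(\varepsilon_v\,\cU) + \deg(\varepsilon_v\Fr^*\cU).
$$
For a vector bundle with an action of $M_n(k)$, applying an idempotent of
rank one divides the degree by $n$. The components of $\cU$ are indexed
by $\tau$ and $\ov\tau$, which are the two embeddings above $v(P)$, and
have degree $-n$. Those of $\Fr^*\cU$ are indexed by $\phi\tau$ and
$\phi\ov\tau$, which are the two embeddings above $v(Q)$, and have degree
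$-np$. The formula follows.
\end{proof}

\section{Lattices in unitary groups}
\label{typeA}

We keep the notation of Section \ref{curves}.

\subsection{Roots of line bundles}

Let $N \geq 1$ and let $(a_v)_{v\in\Sigma}$ be integers. Let
$\ell : \Pi \to \Z/N\Z$ be the homomorphism sending $e_v$ to $a_v$, and
let $\cL = \bigotimes_v\cL_v^{\otimes a_v}$.

\begin{prop}
\label{divisible}
Suppose that $\wt\Gamma_0$ has a finite index subgroup $\Theta$ such that
$\ell(\Theta\cap\Pi) = 0$. Then there is a ring of definition $R$,
containing the $N$-th roots of unity, with the following property: for
every homomorphism from $R$ to an algebraically closed field $k$ and
every morphism $c : \PP^1_k \to \cX_k$, the degree of $c^*\cL$ is
divisible by $N$.
\end{prop}

\begin{proof}
Let $\Gamma' = \Theta/(\Theta\cap\Pi)$, which is a finite index subgroup
of $\Gamma_0$. By the Riemann existence theorem, and the invariance of
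the fundamental group under extension of algebraically closed fields of
characteristic zero, there is a finite \'etale cover $X' \to X$ over
$\Qb$ with $X'(\CC) = \Gamma'\backslash G_\infty/K_\infty$.

The inverse image $\wt K_\infty$ of $K_\infty$ in $\wt G_\infty$ is
connected and simply connected. So the character $\prod_v\chi_v^{a_v}$
has a unique continuous $N$-th root $\chi$ among the characters of
$\wt K_\infty$. For $z \in \Pi$ we have
$\chi(z) = \exp(2\pi i\,\ell(z)/N)$. Therefore $\Theta\cap\Pi$ acts
trivially on the line bundle defined by $\chi$ on
$\wt G_\infty/\wt K_\infty = G_\infty/K_\infty$. This bundle descends to
a topological line bundle on $X'(\CC)$, whose $N$-th power is the
pull-back of $\cL$ by Paragraph \ref{bundles}.

By the comparison of \'etale and singular cohomology, the class of $\cL$
in $H^2_{\text{\'et}}(X',\mu_N)$ is then zero. The Kummer sequence shows
that the pull-back of $\cL$ to $X'$ is the $N$-th power of an algebraic
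line bundle. All of this spreads out. That is, for a suitable ring of
definition containing $\mu_N$, there are a finite \'etale surjective
morphism $\cX' \to \cX$ and a line bundle on $\cX'$ whose $N$-th power is
the pull-back of $\cL$.

Every finite \'etale cover of $\PP^1_k$ is split. So $c$ lifts to
$\cX'_k$, and $c^*\cL$ is an $N$-th power.
\end{proof}

\subsection{Proof of the theorem in type $A$}

\begin{theo}
\label{mainA}
Theorem \ref{main} holds when $G$ is of type $A$.
\end{theo}

\begin{proof}
By Proposition \ref{upper}, it is enough to show that every finite index
subgroup $\Theta$ of $\wt\Gamma_0$ contains $\Pi^{\ev}$. As
$\Pi/(\Theta\cap\Pi)$ is a finite abelian group, we need to see that any
homomorphism $\ell : \Pi \to \Z/N\Z$ which kills $\Theta\cap\Pi$ also
kills $\Pi^{\ev}$. Choose integers $a_v$ lifting the $\ell(e_v)$, and let
$R = \cO_L[1/m']$ be given by Proposition \ref{divisible}. Denote by
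$\omega : \Gal(L/\Q) \to (\Z/N\Z)^\times$ the cyclotomic character.

Let $P$ and $Q$ be disjoint pairs contained in $\Phi$. The places
$v = v(P)$ and $w = v(Q)$ are then in $\Sigma$. By Lemma \ref{CM} (1),
there is $\phi \in \Gal(L/\Q)$ with $\phi P = \ov Q$. By the Chebotarev
density theorem, $\phi$ is the Frobenius element at some maximal ideal of
$R$. The residue characteristic $p$ is odd, and
$p \equiv \omega(\phi) \pmod N$. Applying Proposition \ref{divisible} to
the curve of Theorem \ref{pencil}, we find
\begin{equation}
\label{congr}
a_v \equiv p\,a_w \equiv \omega(\phi)\,a_w \pmod N.
\end{equation}
We may replace $\phi$ by $\phi\gamma$ for any $\gamma$ stabilizing $P$.
So $\omega(\gamma)a_w \equiv a_w$ for all such $\gamma$, which means that
$\exp(2\pi i a_w/N)$ is fixed by the stabilizer of $P$. Lemma \ref{CM}
(2) gives $2a_w \equiv 0$, and then \eqref{congr} gives $a_v \equiv a_w$.
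Thus $\ell$ kills $2e_w$ and $e_v - e_w$.

A pair contained in $\Phi$ and lying over $v$ is the same as a choice of
two embeddings above $\tau_v$, one among the $r_v$ that are in $\Phi$ and
one among the $s_v$ that are not. If $\Sigma$ has at least two elements,
we can therefore take for $v$ and $w$ any two distinct elements of
$\Sigma$. If $\Sigma = \{v\}$, then $r_v$ and $s_v$ are at least $2$ by
\eqref{rank}, and we can find two disjoint pairs over $v$. In both cases
the resulting elements $2e_w$ and $e_v - e_w$ generate $\Pi^{\ev}$.
\end{proof}

\begin{rema}
The last paragraph is the only place where the rank is used. In rank one
any two pairs contained in $\Phi$ meet. By the results recalled in the
introduction, the theorem is false in that case.
\end{rema}

\section{From type $A$ to the other types}
\label{others}

In this section $G$ is admissible and not of type $A$. Let $\Delta$ be
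its root system, $W$ the Weyl group, and
$\rho : \Gal(\ov F/F) \to \Aut(\Delta)/W$ the action on the Dynkin
diagram. Since each $G_v$ has a compact maximal torus, $\rho$ sends every
complex conjugation to the class of $-1$.

\subsection{Results from Galois cohomology}

We recall four results. In the products, $v$ runs through the real places
of $F$.

\begin{theo}
\label{galois}
\leavevmode
\begin{enumerate}
\item \emph{(\cite{Gil}, \cite{Rag04})} Let $G_0$ be the quasi-split
inner form of $G$. For every continuous homomorphism
$\theta : \Gal(\ov F/F) \to \Aut(\Delta)$ lifting $\rho$, there is a
maximal torus of $G_0$ whose root system, with its Galois action, is
isomorphic to $(\Delta,\theta)$.

\item \emph{(\cite[Lemma 10.2]{Kot86})} If $T$ is a compact maximal torus
of a connected semisimple group $H$ over $\R$, then
$H^1(\R,T) \to H^1(\R,H)$ is surjective.

\item \emph{(\cite[Theorem 5.11]{Bor})} Let $H$ be a connected semisimple
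group over $F$, and let $\mu$ be the kernel of its simply connected
cover. Then $H^1(F,H)$ maps bijectively onto the fibre product of
$H^2(F,\mu)$ and $\prod_vH^1(F_v,H)$ over $\prod_vH^2(F_v,\mu)$.

\item \emph{(\cite[I.4.10 and I.4.16]{Mil})} For a finite Galois module
$C$, the map $H^i(F,C) \to \prod_vH^i(F_v,C)$ is surjective for $i=2$ and
bijective for $i=3$.
\end{enumerate}
\end{theo}

\subsection{Construction of unitary subgroups}

\begin{prop}
\label{transfer}
Suppose that we are given a closed subsystem $\Psi \subset \Delta$ of
maximal rank, a union $\Psi'$ of irreducible components of $\Psi$, and a
continuous lift $\theta : \Gal(\ov F/F) \to \Aut(\Delta)$ of $\rho$, such
that:
\begin{enumerate}
\item[(a)] $\theta$ preserves $\Psi$ and sends every complex conjugation
to $-1$;
\item[(b)] the components of $\Psi'$ are of type $A$, consist of long
roots, and form one orbit under $\theta$;
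\item[(c)] the set of non-compact roots of any Hermitian real form has a
translate under $W$ that contains two orthogonal roots of $\Psi'$.
\end{enumerate}
Then Theorem \ref{main} holds for $G$.
\end{prop}

\begin{proof}
Let $T \subset G_0$ be the torus given by Theorem \ref{galois} (1). By
(a) it is compact at all real places, and the semisimple subgroup
$H_0 \supset T$ with root system $\Psi$ is defined over $F$. Let $Z$ be
the centre of $G_0$, and denote quotients by $Z$ with a bar. The group
$G$ is the twist of $G_0$ by a class $z \in H^1(F,\ov G_0)$.

We first work at a real place $v$. By Theorem \ref{galois} (2), $z_v$ is
represented by a cocycle $t_v$ with values in $\ov T$. Twisting by $t_v$
realizes $T$ as a compact maximal torus of $G_v$, and so determines a set
of non-compact roots in $\Delta$. Complex conjugation acts trivially on
$W$, as $-1$ is central. So if we modify $t_v$ by an element of the
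normalizer of $\ov T$, the cohomologous cocycle that we obtain still has
values in $\ov T$, and the set of non-compact roots is translated by the
corresponding element of $W$. By (c), we can therefore assume that $\Psi'$
contains two orthogonal non-compact roots whenever $G_v$ is Hermitian. As
$W$ is transitive on long roots, we can also assume that $\Psi'$ contains
a non-compact root for every other $v \in \Sigma$.

We claim that $z$ comes from a class $y \in H^1(F,\ov H_0)$ whose real
components are the classes of the $t_v$. Let $\mu$ be the kernel of the
simply connected cover of $\ov H_0$. It maps onto $Z$, with some kernel
$C$. Let $\delta \in H^2(F,Z)$ and $c_v \in H^2(F_v,\mu)$ be the
coboundaries of $z$ and $t_v$. Then $c_v$ lifts $\delta_v$. So the image
of $\delta$ in $H^3(F,C)$ vanishes at the real places, and by Theorem
\ref{galois} (4) it is zero. Thus $\delta$ lifts to some
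$c \in H^2(F,\mu)$. By (4) again, we can modify $c$ by an element of
$H^2(F,C)$ so that its real components are the $c_v$. Statement (3) for
$\ov H_0$ now gives a class $y$ with coboundary $c$ and real components
$t_v$, and statement (3) for $\ov G_0$ shows that its image is $z$.

Twisting by $y$, we get a subgroup $H$ of $G$ which is an inner form of
$H_0$. At each real place the inclusion $H \subset G$ is the twist of
$H_0 \subset G_0$ by $t_v$. By (b), $\Psi'$ corresponds to an almost
$F$-simple factor of $H$. Its simply connected cover is
$\Res_{F'/F}G'$, with $G'$ absolutely almost simple of type $A$. The
field $F'$ is totally real, because $-1$ preserves each component of
$\Psi'$. The places $v'$ of $F'$ above $v$ correspond to these
components. Each $G'_{v'}$ has a compact maximal torus, and its
non-compact roots are those of $G_v$ that lie in the component.

Consider two orthogonal non-compact roots in $\Psi'$ at a Hermitian
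place. If they lie in different components, then $G'_\infty$ has two
non-compact factors. If they lie in the same one, then the corresponding
factor is $\SU(r,s)$ with $r,s \geq 2$. So $G'$ is admissible. The roots
of $\Psi'$ are long, so by Lemma \ref{pi1} and the choice of the $t_v$,
the map $\Res_{F'/F}G' \to G$ satisfies the assumptions of Lemma
\ref{funct}. We conclude by Theorem \ref{mainA}.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

The types other than $A$ which have a Hermitian real form are $B_n$,
$C_n$, $D_n$, $E_6$ and $E_7$. We go through them in turn. We denote by
$\kappa : \Gal(\ov F/F) \to \{\pm1\}$ the character of a totally
imaginary quadratic extension of $F$, and by $x_1,\dots,x_n$ the usual
coordinates for the classical root systems.

\subsubsection{Type $B_n$, $n \geq 2$}

Take $\Psi' = \{\pm x_1\pm x_2\}$, and let $\Psi$ be the union of $\Psi'$
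and of the roots in the span of $x_3,\dots,x_n$. Let $\theta_0$ be the
character of a totally real quadratic extension of $F$, with values in
the group generated by the sign change of $x_2$. This sign change
exchanges the two components of $\Psi'$. Set $\theta = \kappa\theta_0$.
The Hermitian form is $\Spin(2,2n-1)$. Up to $W$, its non-compact roots
are those involving $x_1$, so they include $x_1 + x_2$ and $x_1 - x_2$.
Proposition \ref{transfer} applies.

\subsubsection{Type $C_n$, $n \geq 3$}

Take for $\Psi = \Psi'$ the set of long roots, which has $n$ components
of type $A_1$. Let $\theta_0$, with values in $S_n \subset W$, be given
by a totally real extension of $F$ of degree $n$, and set
$\theta = \kappa\theta_0$. All long roots of $\Sp_{2n}(\R)$ are
non-compact, so Proposition \ref{transfer} applies.

\subsubsection{Types $E_6$ and $E_7$}
\label{typeE}

For $E_6$ take $\Psi$ of type $A_5 + A_1$ and $\Psi'$ of type $A_5$. Here
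$\Aut(\Delta) = W\times\{\pm1\}$, and we take for $\theta$ the character
$\rho$, with values in $\{\pm1\}$. For $E_7$ take $\Psi = \Psi'$ of type
$A_7$, and $\theta = \kappa$.

The Hermitian forms have real ranks $2$ and $3$, so they have two
orthogonal non-compact roots. The roots orthogonal to a given root form
an irreducible system, of type $A_5$ or $D_6$ respectively. Hence $W$ is
transitive on pairs of orthogonal roots. This gives (c), and Proposition
\ref{transfer} applies.

\subsubsection{Type $D_4$}

This case includes the triality forms. Let $\Psi = \Psi'$ consist of the
four outer roots of the extended Dynkin diagram and their opposites. The
symmetries of this diagram form a subgroup $S_4 = V\rtimes S_3$ of
$\Aut(\Delta)$, where $V \subset W$ is the Klein group and $S_3$ maps
isomorphically onto $\Aut(\Delta)/W$. Since $-1 \in W$, the homomorphism
$\rho$ kills complex conjugations.

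Let the Galois group act on $V$ through $\rho$, so that cocycles with
values in $V$ are lifts of $\rho$ to $S_4$. The module $V$ is a direct
summand of the permutation module $(\Z/2\Z)^3$. By Kummer theory and weak
approximation, a class in $H^1(F,V)$ can therefore be prescribed at
finitely many places. We choose it trivial at the real places, and given
by a surjective homomorphism to $V$ at one finite place where $\rho$ is
trivial. We get a lift $\theta_0$ of $\rho$ which kills complex
conjugations and is transitive on the four components. Set
$\theta = \kappa\theta_0$.

A Hermitian form has two orthogonal non-compact roots, as in Paragraph
\ref{typeE}. Any two orthogonal roots lie in one of the three subsystems
$\{\pm x_i\pm x_j,\ \pm x_k\pm x_l\}$ with
$\{i,j,k,l\} = \{1,2,3,4\}$. These are permuted transitively by $W$, and
$\Psi$ is one of them. So Proposition \ref{transfer} applies.

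\subsubsection{Type $D_n$, $n \geq 5$}

Here $G$ is the spin group of a skew-Hermitian form of rank $n$ over a
quaternion algebra, possibly split (\cite[\S 26]{KMRT}). Each $G_v$ is
either $\Spin^*(2n)$, or $\Spin(2a,2b)$ with $a + b = n$ and $a \geq b$.
By weak approximation, we can choose four vectors spanning a
non-degenerate submodule of rank $4$ which has signature $(6,2)$ at each
place of the second kind with $b > 0$. Its spin group $G' \subset G$ is
of type $D_4$. It is compact where $G$ is compact, and elsewhere it is
$\Spin^*(8)$ or $\Spin(6,2)$, which are Hermitian. A compact maximal
torus of $G'_v$ extends to one of $G_v$, in such a way that the roots of
$G'_v$ are roots of $G_v$. So Lemma \ref{funct} reduces us to the
previous case.

This completes the proof of Theorem \ref{main}. \qed

\section{Applications}
\label{appl}

\subsection{Residual finiteness of lattices}

Let $\wt H$ be a connected, simply connected semisimple Lie group of real
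rank at least $2$, without compact factors. Assume that its adjoint group
has a compact Cartan subgroup and at least one Hermitian factor. This
holds for instance when its symmetric space is Hermitian. Let
$\Pi \subset \wt H$ be the kernel of the map to the simply connected
complexification. Lemma \ref{pi1} applies to each factor, and we define
$\Pi^{\ev}$ as before. It has finite index in the centre of $\wt H$.

\begin{theo}
\label{lattices}
Let $H = \wt H/Z$, where $Z$ is a central subgroup, and let $\Lambda$ be
an irreducible lattice in $H$. Then $\Lambda$ is residually finite if and
only if $Z$ contains $\Pi^{\ev}$. In particular, if the centre of $H$ is
infinite then no irreducible lattice in $H$ is residually finite.
\end{theo}

\begin{proof}
The lattice $\Lambda$ contains a finite index subgroup of the centre of
$H$, and its image in the adjoint group is an irreducible lattice. By the
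arithmeticity theorem of Margulis (\cite[Chapter IX]{Mar}), this image is
commensurable with the image of an arithmetic subgroup $\Gamma$ of a
simply connected, absolutely almost simple group $G$ over a number field,
whose non-compact archimedean factors are locally isomorphic to the
factors of $\wt H$. A complex simple group has no compact Cartan
subgroup. So the field is totally real, and $G$ is admissible.

The compact factors of $G_\infty$ are simply connected, so $\wt\Gamma$
embeds in $\wt H$. It is commensurable with the inverse image
$\wt\Lambda$ of $\Lambda$. By Theorem \ref{main}, we get
$\res(\wt\Lambda) = \Pi^{\ev}$. If $\Lambda$ is residually finite, then
$\Pi^{\ev}$ has trivial image in $\Lambda$, so it is contained in $Z$.
Conversely, if $\Pi^{\ev} \subset Z$, then $\Lambda$ is the quotient of
the residually finite group $\wt\Lambda/\Pi^{\ev}$ by a finite normal
subgroup. So it is residually finite.
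\end{proof}

\subsection{Goodness}

A group $\Gamma$ is good in the sense of Serre (\cite[I.2.6]{Ser}) if it
has the same cohomology as its profinite completion $\widehat\Gamma$ with
coefficients in any finite module.

\begin{coro}
\label{notgood}
Let $G$ be admissible and let $\Gamma$ be an arithmetic subgroup of
$G(F)$. For every $N \geq 3$, there is a class in $H^2(\Gamma,\Z/N\Z)$
whose restriction to each finite index subgroup is non-zero. In
particular $\Gamma$ is not good.
\end{coro}

\begin{proof}
Let $v$ be a Hermitian place, and let $\ell : \Pi \to \Z/N\Z$ be the
coefficient of $e_v$. Consider the class of the push-out of $\wt\Gamma$
along $\ell$. If it vanishes on a finite index subgroup $\Gamma'$, then
$\ell$ extends to a homomorphism $\wt\Gamma' \to \Z/N\Z$. By Theorem
\ref{main} this forces $\ell(2e_v) = 0$, which is false. Finally, a class
coming from $\widehat\Gamma$ vanishes on some finite index subgroup.
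\end{proof}

\subsection{Weights of automorphic forms}

Suppose that all the non-compact factors of $G_\infty$ are Hermitian. A
multiplier system of weight $(k_v) \in \CC^\Sigma$ for $\Gamma$ amounts
to a homomorphism $\wt\Gamma \to \CC^\times$ sending each $e_v$ to
$\exp(2\pi ik_v)$.

\begin{coro}
\label{weights}
Let $G$ be admissible. If some arithmetic subgroup of $G(F)$, congruence
or not, has a multiplier system of weight $(k_v)$, then either all the
$k_v$ are in $\Z$, or they are all in $\frac12 + \Z$.
\end{coro}

\begin{proof}
The group $\wt\Gamma$ is finitely generated, so its image in $\CC^\times$
is residually finite. By Theorem \ref{main}, the homomorphism kills all
the elements $2e_v$ and $e_v - e_w$.
\end{proof}

\subsection{Example: quaternionic surfaces}

Let $F$ be a real quadratic field, with real places $v$ and $w$. Let $G$
be the norm one group of a quaternion division algebra over $F$ which is
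split at $v$ and $w$, and let $\Gamma$ be a torsion-free arithmetic
subgroup. With $\mathfrak{H}$ the upper half-plane, consider
$$
Y = \Gamma\backslash(\SL_2(\R)\times\mathfrak{H}).
$$
It is a closed aspherical manifold of dimension $5$, and a circle bundle
over the compact Shimura surface
$\Gamma\backslash(\mathfrak{H}\times\mathfrak{H})$. Its fundamental group
is $\wt\Gamma/\Z e_w$. The class of the fibre has infinite order, and it
is the image of $e_v + e_w \in \Pi^{\ev}$. So it dies in every finite
quotient of $\pi_1(Y)$, and every finite cover of $Y$ is pulled back from
the surface.

\begin{thebibliography}{KMRT98}

\bibitem[Bor98]{Bor}
M.~Borovoi, \emph{Abelian Galois cohomology of reductive groups},
Mem. Amer. Math. Soc. \textbf{132} (1998), no.~626.

\bibitem[BD01]{BD}
J.-L. Brylinski and P.~Deligne, \emph{Central extensions of reductive
groups by $K_2$}, Publ. Math. IH\'ES \textbf{94} (2001), 5--85.

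\bibitem[CKV15]{CKV}
M.~Chen, M.~Kisin and E.~Viehmann, \emph{Connected components of affine
Deligne--Lusztig varieties in mixed characteristic}, Compos. Math.
\textbf{151} (2015), 1697--1762.

\bibitem[Del78]{Del78}
P.~Deligne, \emph{Extensions centrales non r\'esiduellement finies de
groupes arithm\'etiques}, C. R. Acad. Sci. Paris S\'er. A \textbf{287}
(1978), 203--208.

\bibitem[Del96]{Del96}
P.~Deligne, \emph{Extensions centrales de groupes alg\'ebriques
simplement connexes et cohomologie galoisienne}, Publ. Math. IH\'ES
\textbf{84} (1996), 35--89.

\bibitem[Gil04]{Gil}
P.~Gille, \emph{Type des tores maximaux des groupes semi-simples},
J. Ramanujan Math. Soc. \textbf{19} (2004), 213--230.

\bibitem[Hil21]{Hil}
R.~M. Hill, \emph{Residual finiteness of extensions of arithmetic
subgroups of $\SU(d,1)$ with cusps}, preprint, 2021.

\bibitem[Kna02]{Kna}
A.~W. Knapp, \emph{Lie groups beyond an introduction}, 2nd ed.,
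Birkh\"auser, 2002.

\bibitem[KMRT98]{KMRT}
M.-A. Knus, A.~Merkurjev, M.~Rost and J.-P. Tignol, \emph{The book of
involutions}, Amer. Math. Soc., 1998.

\bibitem[Kot86]{Kot86}
R.~E. Kottwitz, \emph{Stable trace formula: elliptic singular terms},
Math. Ann. \textbf{275} (1986), 365--399.

\bibitem[Kot92]{Kot92}
R.~E. Kottwitz, \emph{Points on some Shimura varieties over finite
fields}, J. Amer. Math. Soc. \textbf{5} (1992), 373--444.

\bibitem[Mar91]{Mar}
G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups},
Springer, 1991.

\bibitem[Mil06]{Mil}
J.~S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., BookSurge,
2006.

\bibitem[MB81]{MB}
L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es
ab\'eliennes sur $\PP^1$. II. Exemples}, Ast\'erisque \textbf{86} (1981),
125--140.

\bibitem[PR96]{PR96}
G.~Prasad and A.~S. Rapinchuk, \emph{Computation of the metaplectic
kernel}, Publ. Math. IH\'ES \textbf{84} (1996), 91--187.

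\bibitem[PR10]{PR10}
G.~Prasad and A.~S. Rapinchuk, \emph{Developments on the congruence
subgroup problem after the work of Bass, Milnor and Serre}, in Collected
papers of John Milnor, V, Amer. Math. Soc., 2010.

\bibitem[Rag84]{Rag84}
M.~S. Raghunathan, \emph{Torsion in cocompact lattices in coverings of
$\Spin(2,n)$}, Math. Ann. \textbf{266} (1984), 403--419.

\bibitem[Rag04]{Rag04}
M.~S. Raghunathan, \emph{Tori in quasi-split groups}, J. Ramanujan Math.
Soc. \textbf{19} (2004), 281--287.

\bibitem[Ser97]{Ser}
J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Sto24]{Sto}
M.~Stover, \emph{Residual finiteness and discrete subgroups of Lie
groups}, preprint, 2024.

\bibitem[ST22]{ST}
M.~Stover and D.~Toledo, \emph{Residual finiteness of central extensions
of arithmetic lattices in $\mathrm{PU}(n,1)$}, Michigan Math. J.
\textbf{72} (2022), 559--597.

\bibitem[TX16]{TX}
Y.~Tian and L.~Xiao, \emph{On Goren--Oort stratification for quaternionic
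Shimura varieties}, Compos. Math. \textbf{152} (2016), 2134--2220.

\end{thebibliography}

\end{document}
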